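\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Rigidity and ductility of random polycrystals\\ with fewer than five slip systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a three-dimensional Poisson--Voronoi polycrystal with independent, uniformly distributed orientations, whose grains have fewer than the five easy modes of deformation required by the von Mises criterion. For the two modes of rock salt and of cubic-to-tetragonal shape-memory alloys, we prove that the aggregate is rigid, even if its grains slide freely on each other. This establishes, for this model, the tetragonal case of a conjecture of Bhattacharya and Kohn. For the four basal and prismatic modes of a hexagonal crystal, we prove that the aggregate is ductile, as predicted by Hutchinson in 1977. The first result rests on a Korn-type inequality under a non-penetration condition, modeled on the one found by Dalibard and G\'erard-Varet for rough walls.
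\end{abstract}

{\small {\em Keywords:} Polycrystals, von Mises criterion, stochastic homogenization, Korn inequality, percolation}

\section{Introduction}

A single crystal deforms easily along a few modes only, generated by its slip systems or by its martensitic variants. In a polycrystal these modes are rotated from one grain to the next, and the grains must keep fitting together. Since von Mises \cite{Mises} and Taylor \cite{Taylor}, the usual rule has been that ductility calls for five independent easy modes. Each grain can then follow any volume preserving strain imposed on the sample.

\medskip
Many materials have fewer. The easy slip systems of rock salt span two modes, those of olivine three, and basal and prismatic slip in a hexagonal crystal span four. The argument above says nothing about them, since the strain need not be the same in all grains. The same question arises for shape-memory alloys: the strains that a cubic-to-tetragonal crystal can recover fill a two-dimensional set, and one wants to know what is left of them in a polycrystal.

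\medskip
We shall work with the standard random model. The {\em nuclei} form a Poisson process of unit intensity in $\R^3$, and the {\em grains} are their closed Voronoi cells. Each grain $G$, with nucleus $x_G$, carries a rotation $R_G\in SO(3)$. Given the nuclei, these rotations are independent and uniformly distributed. The easy modes form a space $\cS$ of trace-free symmetric matrices, and we set $\cS(x):=R_G\,\cS\,R_G^t$ for $x\in G$. Our two cases are
\begin{align}
\cS_2&:=\{e \text{ diagonal},\ \operatorname{tr}e=0\}, \tag{Cu}\\
\cS_4&:=\{e \text{ symmetric},\ \operatorname{tr}e=0,\ e_{33}=0\}. \tag{Hex}
\end{align}
The first one describes both rock salt and the cubic-to-tetragonal transformation. The second one describes basal and prismatic slip.

Let $D(u)$ be the symmetric gradient and $Q_L:=(0,L)^3$. For a trace-free symmetric matrix $E$, $p\ge1$ and $M\ge 1$, the effective potential is
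\begin{equation}\label{Phi}
\Phi_M(E):=\lim_{L\to\infty}\frac1{L^3}\,\EE\inf_u\int_{Q_L}\Big(|D(u)|^p+M\dist\big(D(u),\cS(x)\big)^p\Big)dx,
\end{equation}
where $u$ runs over the divergence-free fields of $Ex+W^{1,p}_0(Q_L)$. The limit exists by subadditivity, see \cite{DM}. The {\em contrast} $M$ is the resistance of the hard modes relative to the easy ones. Up to constants, the integrand is the dissipation of power-law creep with exponent $n$ when $p=1+1/n$, and that of perfect plasticity when $p=1$. Jensen's inequality and the test field $Ex$ give
\begin{equation}\label{trivial}
|E|^p\le\Phi_M(E)\le(1+M)|E|^p .
\end{equation}
The problem is to locate $\Phi_M$ between these bounds when $M$ is large.

\medskip
Two predictions have been made.
\begin{enumerate}
\item {\em Two modes are not enough.} Bhattacharya and Kohn \cite{BK96,BK97} conjectured that, special arrangements of grains aside, a polycrystal has no recoverable strain when Taylor's uniform strain construction provides none. The cubic-to-tetragonal transformation is their basic example.
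\item {\em Four modes are enough.} Hutchinson \cite{Hut} inferred from a self-consistent computation that a hexagonal polycrystal flows with basal and prismatic slip alone.
\end{enumerate}
Both agree with the self-consistent estimates of Nebozhyn, Gilormini and Ponte Casta\~neda \cite{NGP}, which grow like $M^{(4-k)/2}$ for $k=2,3,4$ easy modes.

The rigorous results are of a different nature. Kohn and Little \cite{KL}, Goldsztein \cite{Go}, and Garroni and Kohn \cite{GK} improved the Taylor bound in two-dimensional or scalar model problems, by estimates that do not involve the detailed arrangement of the grains. Rigid and flexible examples with special geometries are given in \cite{BK97,CB}, and they show that this arrangement matters. Random Voronoi polycrystals were studied numerically by Bhattacharya and Suquet \cite{BS}, in a scalar planar model. To our knowledge, neither prediction has been proved for a random polycrystal in three dimensions.

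\medskip
Our starting point comes from fluid mechanics. The non-penetration condition $u\cdot\nu=0$ at a wall prescribes one component of the velocity only. Dalibard and G\'erard-Varet \cite[Section 2]{DGV}, building on \cite{CFS} and on the Korn inequality of \cite{DV}, showed that at a rough wall it is as coercive as the no-slip condition. One carries the known component along segments, collects these components from points where the normals differ, and finally discards the rigid motions by a non-degeneracy condition on the wall.

In this article we run that argument inside a polycrystal. The grain boundaries play the part of the rough wall, and the segments follow the directions in which a grain cannot stretch. As in \cite{DGV}, non-penetration turns out to be all that is needed. We say that $u$ is a {\em sliding field} on a family of grains if it is $W^{1,1}$ in each of them, and if its two normal traces on each common face agree. Its strain $D(u)$ is computed grain by grain. Our first result is

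\begin{theorem}\label{rigid}
Let $\cS=\cS_2$ and $1<p<\infty$. There exists $c_p>0$ such that, for every symmetric matrix $E$,
$$
\liminf_{L\to\infty}\frac1{L^3}\,\EE\inf_u\int_{Q_L}\dist\big(D(u),\cS(x)\big)^p\,dx\ \ge\ c_p|E|^p,
$$
where $u$ runs over the sliding fields equal to $Ex$ outside $Q_L$. In particular, $\Phi_M(E)\ge c_pM|E|^p$ for trace-free $E$.
\end{theorem}

Thus the upper bound in \eqref{trivial} has the right order. In the model of \cite{BK97}, once the isotropic part of the transformation strain is removed, the energy of a cubic-to-tetragonal crystal is comparable to the squared distance to a triangle contained in $\cS_2$. The case $p=2$ shows that the polycrystal has no recoverable strain, and that its energy grows quadratically near the origin. The theorem also holds a fortiori for $\cS=\{0\}$. It then says that elastic grains with freely sliding boundaries, as considered by Zener \cite{Zener}, form a solid with positive moduli.

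\medskip
Our second result shows that the von Mises criterion is not necessary.

\begin{theorem}\label{ductile}
Let $\cS=\cS_4$ and $1\le p<\infty$. There exists $C_p$ such that $\Phi_M(E)\le C_p|E|^p$ for all trace-free symmetric $E$ and all $M\ge1$.
\end{theorem}

Here the lower bound in \eqref{trivial} has the right order. The proof builds a locally Lipschitz flow, with no sliding, that uses the easy modes only.

The constraint $D(u)\in\cS$ imposes $6-k$ equations on three unknowns, so that our two cases lie on either side of the determined case $k=3$. We do not treat that case, which includes the cubic-to-trigonal part of the conjecture of \cite{BK97}. Nor do we treat other spaces of dimension two or four, or the endpoint $p=1$ in Theorem \ref{rigid}.

\medskip
Section \ref{sec2} gathers the non-degeneracy properties of the polycrystal. In section \ref{sec3} we establish the Korn-type inequality, from which Theorem \ref{rigid} is deduced in section \ref{sec4}. Section \ref{sec5} contains the proof of Theorem \ref{ductile}.

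\section{The non-degeneracy conditions}\label{sec2}

\subsection{Grains in general position}

The following facts hold almost surely \cite{Moller}. The grains are bounded convex polyhedra, which meet face to face and form a locally finite family. A face belongs to two grains, an edge to three, and a vertex to four. The four grains at a vertex pairwise share a face, and their nuclei are affinely independent. The face between $G$ and $G'$ lies in the bisector plane of $x_G$ and $x_{G'}$. We write $\Sigma_G$ for the union of the edges of $G$.

\medskip
In a grain with rotation $R$, let $a_1,\dots,a_4$ be the images under $R$ of
$$(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1),$$
and let $c:=Re_3$. Then $\sum a_i=0$ and $\sum a_i\otimes a_i=4I$. For a symmetric matrix $e$,
$$
e\in R\cS_2R^t\iff ea_i\cdot a_i=0\ \ \forall i,
\qquad
e\in R\cS_4R^t\iff \operatorname{tr}e=0,\ \ ec\cdot c=0 .
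$$
A cubic grain is therefore inextensible along four families of lines. A hexagonal grain is incompressible, and inextensible along one family. Given a direction $d$, we call {\em $d$-bridge} of $G$ a segment of positive length, parallel to $d$, with both ends on $\Sigma_G$.

\begin{lemma}\label{generic}
Almost surely, the following properties hold.
\begin{itemize}
\item[i)] In each grain, no $d\in\{a_1,\dots,a_4,c\}$ is parallel to a face or orthogonal to an edge. There are finitely many $d$-bridges, and they contain neither a vertex nor the nucleus. The $c$-bridges of distinct grains are disjoint.
\item[ii)] Let $\nu$ be the normal to a face between $G$ and $G'$, and let primes refer to $G'$. Then the numbers $\kappa_i:=a_i\cdot\nu$ are distinct, and $\det(c,c',\nu)\ne0$. The six tangent vectors $\tau_{ij}:=\kappa_ia_j-\kappa_ja_i$, $i<j$, and the six vectors $\tau'_{ij}$ are pairwise non-collinear.
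\item[iii)] Let $c_1,c_2,c_3$ be the axes of the grains around an edge. The vectors $m_1:=c_2\times c_3$, $m_2:=c_3\times c_1$, $m_3:=c_1\times c_2$ form a basis, and none of the vectors $\xi_i:=c_i\times m_i$ is orthogonal to the edge.
\end{itemize}
\end{lemma}

\begin{proof}
Fix the nuclei. Two edges of a grain are joined by at most one $d$-bridge, unless they lie in a common plane parallel to $d$. A given point lies on a $d$-bridge only if $d$ belongs to a finite union of planes. We apply this remark to the vertices, to the nucleus, and to the ends of the bridges of the neighbouring grains, whose rotations are independent. This gives i).

For ii), note that $\tau_{ij}=(a_i\times a_j)\times\nu$, and that the six vectors $a_i\times a_j$ are pairwise non-collinear. Each condition in ii) and iii) thus fails only on the zero set of a non-zero analytic function of the rotations.
\end{proof}

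\subsection{Normal traces on three faces}

Let $\cP_R$ be the space of polynomial fields $U$ of degree at most $15$ with $D(U)\in R\cS_2R^t$. The value $15$ will appear in section \ref{sec3}. This space is invariant under translations of $x$, its elements are divergence-free, and its dimension $N_0$ does not depend on $R$. It contains the space $\mathcal R$ of {\em rigid motions} $x\mapsto b+\omega\times x$. For a triple of vectors $\nu=(\nu_1,\nu_2,\nu_3)$, we denote by $T_\nu U$ the triple of the restrictions of $U\cdot\nu_j$ to the planes $\nu_j^\perp$.

\begin{lemma}\label{three}
For almost every triple $\nu$:
\begin{itemize}
\item[i)] $T_\nu$ is injective on $\cP_R$ for almost every $R$;
\item[ii)] a triple of functions outside $T_\nu\mathcal R$ belongs to $T_\nu\cP_R$ only for a null set of rotations $R$.
\end{itemize}
\end{lemma}

\begin{proof}
We first treat the full trace on one plane. We then show, in the spirit of \cite{DGV}, that normal traces on three slightly tilted planes carry the same information.

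\medskip
$\bullet$ Write $x=(y,x_3)$ and $a_i=(\alpha_i,\kappa_i)$, and call $R$ transversal if no $\kappa_i$ vanishes. As $U\cdot a_i$ is constant along $a_i$, a field $U\in\cP_R$ is then determined by its trace $w=(w',w_3)$ on $\{x_3=0\}$. Moreover $\sum_i(w\cdot a_i)(y-x_3\alpha_i/\kappa_i)=0$. Differentiating in $x_3$, we get
\begin{equation}\label{poles}
\sum_{i=1}^4\kappa_i^{-k}(\alpha_i\cdot\na)^k(w\cdot a_i)=0,\qquad k=1,2 .
\end{equation}
Assume that $w$ is such a trace for every transversal $R$. For any $t\in\R^2$ of length $\sqrt3$, we can let $R$ tend to a rotation for which $a_1=(t,0)$ and $\kappa_2\kappa_3\kappa_4\neq0$. Multiplying the case $k=1$ by $\kappa_1$, we obtain in the limit $(t\cdot\na)(w'\cdot t)=0$. Hence $w'$ is a planar rigid motion. The case $k=2$ now reads $\sum\kappa_i^{-1}(\alpha_i\cdot\na)^2w_3=0$, and the same limit shows that $w_3$ is affine. So $w$ is the trace of a rigid motion.

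The dimension being finite, there are transversal $R_1,\dots,R_m$, with $m\ge2$, such that fields $U^k\in\cP_{R_k}$ with a common trace are all equal to one rigid motion.

\medskip
$\bullet$ Take $\nu^\eta:=(e_3,\,e_3-\eta e_1,\,e_3-\eta e_2)$. For a divergence-free $U$ with trace $w$, and $j=1,2$,
$$
U(y,\eta y_j)\cdot(e_3-\eta e_j)=w_3(y)-\eta\,\big(w_j+y_j\dv w'\big)(y)+O(\eta^2).
$$
Subtract the first component of $T_{\nu^\eta}U$ from the two others, and divide these by $-\eta$. The resulting linear map has the same kernel as $T_{\nu^\eta}$, and it converges as $\eta\to0$ to
$$T^0U:=(w_3,\ w'+y\dv w').$$
If $T^0U=0$, the polynomial $\theta=\dv w'$ satisfies $3\theta+y\cdot\na\theta=0$. Hence $\theta=0$, and then $w=0$. The system $T^0U^1=\dots=T^0U^m$, $U^k\in\cP_{R_k}$, has therefore a six-dimensional space of solutions. As the rank is lower semicontinuous, the system
\begin{equation}\label{system}
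T_\nu U^1=\dots=T_\nu U^m,\qquad U^k\in\cP_{R_k},
\end{equation}
has for $\nu=\nu^\eta$, $\eta\neq0$ small, no solutions but $U^1=\dots=U^m\in\mathcal R$.

\medskip
$\bullet$ Write $U^k=R_k\tilde U^k(R_k^t\,\cdot)$ with $\tilde U^k\in\cP_I$, and represent the normal traces by the polynomials $x\mapsto\nu_j\cdot U^k(\nu_j\times x)$. The matrix of \eqref{system} is then polynomial in $(\nu,R_1,\dots,R_m)$. So the last conclusion holds for almost every $\nu$ and almost every $(R_1,\dots,R_m)$. Taking $U^2=\dots=U^m=0$ gives i). Choosing all the $R_k$ in a given set of positive measure gives ii).
\end{proof}

The set of quadruples $(x_0,\dots,x_3)$ for which $\nu_j=x_j-x_0$ is exceptional in this lemma is Lebesgue negligible. Almost surely, no four distinct nuclei form such a quadruple. Thus Lemma \ref{three} applies to the three faces of any grain at any of its vertices, and the injectivity in i) holds there for its actual rotation.

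\subsection{Good blocks}\label{blocks}

The constants in our local estimates are finite, but they blow up near degenerate configurations and need not be integrable. We get around this by a standard block argument.

Let $\delta\in(0,1/100)$ be an absolute constant. It will be subject to one smallness condition in section \ref{sec3} and one in section \ref{sec5}. For $\ell>0$ and $z\in\Z^3$, let $B_z^k$ be the open ball with center $\ell z$ and radius $k\ell$. We consider the event
\begin{center}
{\em $(A_z)$\quad Every point of $B_z^8$ is within distance $\delta\ell/2$ of a nucleus.}
\end{center}
Its probability tends to $1$ as $\ell\to\infty$. On $A_z$, the grains that meet $B_z^7$ have diameter at most $\delta\ell$, and are determined by the nuclei in $B_z^9$.

In each of the two proofs we shall define a stationary family of random constants $K_z$. They depend only on the nuclei and rotations in $B^9_z$, and are almost surely finite on $A_z$. All auxiliary choices (radii, directions, cut-off functions) are made by a fixed rule, taking the first suitable element of a countable list in coordinates centered at a nucleus. They are thus measurable and commute with translations.

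We call $z$ {\em good} if $A_z$ holds and $K_z\le K$, and {\em bad} otherwise. The field of good sites has a range of dependence that does not depend on $\ell$ or $K$. Its density is as close to $1$ as we like, if we take first $\ell$ and then $K$ large. By the theorem of Liggett, Schonmann and Stacey \cite{LSS}, it then dominates an independent Bernoulli field whose density is also as close to $1$ as we like. We fix $\ell$ and $K$ so that the two following properties hold.
\begin{itemize}
\item[(P1)] Call two sites adjacent if the cubes $\ell(z+[-\frac12,\frac12]^3)$ touch. The diameter of the cluster of bad sites containing a given site has an exponential tail.
\item[(P2)] Let $\alpha,\beta\in\Z^3$ be linearly independent and $z\in\Z^3$. Almost surely, there is a smallest function $h:\Z\to\{1,2,\dots\}$ such that $|h(j+1)-h(j)|\le1$ and $z+j\alpha+h(j)\beta$ is good for all $j$. The variable $H(z):=h(0)$ has an exponential tail.
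\end{itemize}
For independent sites of density close to $1$, the first property follows by counting paths, and the second is the Lipschitz percolation theorem of \cite{DDGHS}. Both are preserved when good sites are added.

\section{A Korn-type inequality for sliding grains}\label{sec3}

In this section and the next one, $\cS=\cS_2$. Let $Y_G$ be the union of the $a_i$-bridges of $G$, $1\le i\le4$. We denote by $\bar u(x_G)$ the average of $u$ against a fixed smooth radial kernel, centered at $x_G$, with radius $\frac12\dist(x_G,\pa G\cup Y_G)$. If $u$ is affine in $G$, then $\bar u(x_G)=u(x_G)$.

\begin{proposition}\label{korn}
Almost surely on $A_z$, there is a constant $K_z<\infty$ with the following property. For every sliding field $u$ on the grains that meet $B_z^6$, there is a rigid motion $r$ such that
\begin{equation}\label{kornineq}
|\bar u(x_G)-r(x_G)|\le K_z\sum_{G'\cap B_z^6\neq\emptyset}\int_{G'}\dist\big(D(u),\cS(x)\big)\,dx
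\qquad\text{whenever } x_G\in B_z^5 .
\end{equation}
\end{proposition}

The restriction to the nuclei cannot be dispensed with. Indeed, one obtains a sliding field with no strain by spinning all the grains about their nuclei with the same angular velocity.

\medskip
Let $\cK$ be the family of grains that meet $B^5_z$, and $\cK^+$ the family of grains that share a vertex with one of them. We say that a linear functional of $u$ is {\em controlled} if it is bounded by a constant times the sum in \eqref{kornineq}. The constant may depend on the polycrystal, but not on $u$. If $h$ is a function on an open set $O$ that depends linearly on $u$, we write $h\approx0$ on $O$ when $\int h\varphi$ is controlled for each $\varphi\in C_c^\infty(O)$. This property is local, and is preserved by differentiation in the sense of distributions.

We shall use the following fact. If $O$ is connected and all derivatives of $h$ of order $16$ are $\approx0$, then
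\begin{equation}\label{poly}
h-P\approx0\ \text{ on }O,\quad\text{for a polynomial $P$ of degree at most $15$, linear in $u$.}
\end{equation}
To see it, fix test functions $\theta_\gamma$ dual to the monomials $y^\gamma$, $|\gamma|\le15$, and set $P=\sum(\int h\theta_\gamma)y^\gamma$. Then $\int(h-P)\varphi=\int h\tilde\varphi$, where the test function $\tilde\varphi$ has vanishing moments up to order $15$. Such a function is a finite sum of derivatives of order $16$ of test functions in $O$. This is proved by repeated integration in a rectangle, and then by moving the moments along chains of rectangles.

\medskip
The proof of the proposition has four steps.
\begin{enumerate}
\item On each face, the traces of $u$ are polynomial up to controlled errors.
\item The same holds in each grain.
\item Polynomial fields that slide on each other are rigid in all but a bounded number of grains.
\item Rigidity spreads from there to the whole block.
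\end{enumerate}

\medskip
{\em Step 1.} Let $G\in\cK^+$. We set $q_i:=u\cdot a_i$ in $G$, so that
\begin{equation}\label{fibres}
\sum_{i=1}^4q_i=0,\qquad \|\pa_{a_i}q_i\|_{L^1(G)}\le C\int_G\dist\big(D(u),\cS(x)\big).
\end{equation}
Let $F$ be an open face of $G$, with normal $\nu$, shared with $G'$. We denote by $w_i$ the trace of $q_i$ on $F$, and by $d_{ij}=d_{ji}$ the derivative along $\tau_{ij}$, $i<j$. We claim that
\begin{equation}\label{cubic}
\Big(\prod_{j\neq i}d_{ij}\Big)w_i\approx0\quad\text{on }F,\qquad 1\le i\le4 .
\end{equation}
Take $i=1$. In the interior of $G$ we have $\pa_{a_1}q_1\approx0$, and
$$\pa_{a_2}\pa_{a_3}\pa_{a_4}q_1=-\pa_{a_2}\pa_{a_3}\pa_{a_4}(q_2+q_3+q_4)\approx0 .$$
Since $d_{1j}=\kappa_1\pa_{a_j}-\kappa_j\pa_{a_1}$, it follows that $d_{12}d_{13}d_{14}\,q_1\approx0$ there. We test this relation with the function $y+sa_1\mapsto\varphi(y)\chi(s)$, where $\varphi\in C_c^\infty(F)$, and $\chi$ has integral one and is supported close to $0$, on the side of $G$. The derivatives $d_{1j}$ act on $\varphi$ only. By \eqref{fibres}, replacing $q_1(y+sa_1)$ by $w_1(y)$ produces a controlled error. This proves \eqref{cubic}.

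Let $\Pi$ be the product of the six $d_{ij}$, and $\Pi_{ij}$ the same product with $d_{ij}$ left out. Let $\Pi'$ be the analogue of $\Pi$ for $G'$. By \eqref{cubic}, $\Pi w_k\approx0$ for all $k$, and the same holds on the other side with $\Pi'$. The normal trace $\frac14\sum\kappa_kw_k$ is common to both sides, so that
$$\Pi'\sum_k\kappa_kw_k\approx0 .$$
This is the only information that we take from $G'$. Now $\Pi_{12}w_3\approx0$ and $\Pi_{12}w_4\approx0$, again by \eqref{cubic}. Hence
$$\Pi_{12}(w_1+w_2)\approx0,\qquad \Pi'\Pi_{12}(\kappa_1w_1+\kappa_2w_2)\approx0 .$$
As $\kappa_1\ne\kappa_2$, we get $\Pi'\Pi_{12}w_k\approx0$ for all $k$, and likewise for every $\Pi_{ij}$.

We view these operators as homogeneous polynomials in two variables. By Lemma \ref{generic} ii), the $\Pi_{ij}$ form a basis of the forms of degree $5$. Moreover $\Pi$ and $\Pi'$ are coprime, so every form of degree $11$ is a combination of them with polynomial coefficients. Therefore all tangential derivatives of order $16$ of the $w_k$ are $\approx0$ on $F$.

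\medskip
{\em Step 2.} Let $\pi_i$ be the orthogonal projection along $a_i$, and let $O_i$ be the union of the projections of the open faces of $G$. It is the interior of the polygon $\pi_i(G)$, minus the projections of the $a_i$-bridges. These are finitely many points, so $O_i$ is connected.

Let $h_i(y)$ be the mean of $q_i$ over the chord $G\cap\pi_i^{-1}(y)$. By \eqref{fibres}, the difference between $q_i$ and $h_i\circ\pi_i$ is bounded in $L^1$, in $G$ and on each face, by a constant times the sum in \eqref{kornineq}. So Step 1 and \eqref{poly} apply to $h_i$ on $O_i$. They provide polynomials $P_i$ such that
$$q_i-P_i\circ\pi_i\approx0\quad\text{on each open face of $G$, and on the interior of $G\setminus Y_G$.}$$
Since $\sum q_i=0$, the coefficients of $\sum P_i\circ\pi_i$ are controlled. The quadruples $(P_i)$ for which this sum vanishes correspond exactly to the fields $U\in\cP_{R_G}$, through $U\cdot a_i=P_i\circ\pi_i$. Projecting onto them, we find $U^G\in\cP_{R_G}$, linear in $u$, such that
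\begin{equation}\label{UG}
u-U^G\approx0\quad\text{on each open face of $G$, and on the interior of $G\setminus Y_G$.}
\end{equation}
In particular, if two grains $G,G'\in\cK^+$ share a face, the {\em matching condition}
\begin{equation}\label{match}
(U^G-U^{G'})\cdot(x_G-x_{G'})=0\quad\text{on the plane of this face}
\end{equation}
holds up to a polynomial with controlled coefficients.

\medskip
{\em Step 3.} We now study the exact solutions of \eqref{match}. The edges of the grains of $\cK$ form a connected graph $\Gamma$. When we explore $\Gamma$ edge by edge, each new vertex brings at most one new grain. So we can order $\cK^+$ as $G_1,\dots,G_n$, using the nuclei only, in such a way that each $G_k$, $k\ge4$, shares a vertex with three earlier grains.

Let $V_k$ be the space of families $U^{G_j}\in\cP_{R_{G_j}}$, $j\le k$, that satisfy \eqref{match} on all faces common to two of these grains. For $k\ge4$, the restriction map $V_k\to V_{k-1}$ is injective by Lemma \ref{three} i). We call $k$ {\em exceptional} if it is not onto. Since $\dim V_3\le3N_0$, there are at most $3N_0$ exceptional indices.

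We claim that, almost surely, if $k\ge4$ is not exceptional then $U^{G_k}$ is a rigid motion for every element of $V_k$. Condition on the nuclei and on the first $k-1$ rotations. An element of $V_{k-1}$ prescribes the normal traces of $U^{G_k}$ on the three faces at the vertex chosen above. There are two cases.
\begin{itemize}
\item For some element, these traces are not those of a rigid motion. By Lemma \ref{three} ii), this element almost surely has no extension, and $k$ is exceptional.
\item For every element, they are those of a rigid motion. By Lemma \ref{three} i), $U^{G_k}$ can only be this rigid motion.
\end{itemize}
The claim follows. Thus, for an element of $V_n$, at most $3N_0+3$ of the fields $U^G$ are not rigid motions.

We take $\delta$ so small that the unit ball contains $3N_0+4$ points at mutual distances larger than $5\delta$. On $A_z$, we can then find $3N_0+4$ edges of $\Gamma$, no two of which belong to a common grain. Around one of them, the three fields are rigid motions.

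\medskip
{\em Step 4.} Write these three fields as $U^j(x)=y_j+\omega_j\times(x-x_j)$, where $x_1,x_2,x_3$ are the nuclei. On the bisector plane of $x_i$ and $x_j$, condition \eqref{match} is equivalent to
$$(y_i-y_j)\cdot(x_i-x_j)=0,\qquad(\omega_i-\omega_j)\times(x_i-x_j)=0 .$$
The first relations say that the triangle $x_1x_2x_3$ is not stretched. So $y_j=r(x_j)$ for a unique rigid motion $r$. The second ones give $\omega_i-\omega_j=\lambda_{ij}(x_i-x_j)$, and summing around the triangle shows that the $\lambda_{ij}$ are equal. So $\omega_j=\omega_0+\lambda x_j$ for some $\omega_0$ and $\lambda$.

Let $x_4$ be the nucleus of the fourth grain at an end of the edge. The rigid motion
$$x\mapsto r(x_4)+(\omega_0+\lambda x_4)\times(x-x_4)$$
matches $U^1,U^2,U^3$. By Lemma \ref{three} i), it is the field of that grain. We repeat this argument along the connected graph $\Gamma$. We conclude that, for every element of $V_n$, all the $U^G$ are rigid motions, and $U^G(x_G)=r(x_G)$ with a single $r$.

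\medskip
Let us return to $u$. By Step 2, and because the spaces are finite-dimensional, the family $(U^G)_{G\in\cK^+}$ differs from an element of $V_n$ by polynomials with controlled coefficients. By \eqref{UG}, the difference between $\bar u(x_G)$ and the corresponding average of $U^G$ is controlled. This gives \eqref{kornineq}, and ends the proof of Proposition \ref{korn}. \qed

\section{Estimates for two slip systems}\label{sec4}

We now prove Theorem \ref{rigid}. The good sites are defined with the constants $K_z$ of Proposition \ref{korn}. From here on, $C$ may depend on $\ell$, $K$ and $p$, which are fixed.

Let $u$ be a sliding field equal to $Ex$ outside $Q_L$. For a good site $y$, let $r_y$ be the rigid motion given by the proposition, and set
$$\eps_y:=\int_{B^7_y}\dist\big(D(u),\cS(x)\big)\,dx .$$
On $A_y$, an affine map is controlled by its values at the nuclei in $B^1_y$. Hence, if $y$ and $y'$ are good and $|y-y'|\le3$,
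\begin{equation}\label{neighbours}
|r_y(x)-r_{y'}(x)|\le C(\eps_y+\eps_{y'})\big(1+|x/\ell-y|\big),\qquad x\in\R^3 .
\end{equation}
If $y$ is good and $B^7_y$ does not meet $Q_L$, then $\bar u(x_G)=Ex_G$ for the nuclei in $B^1_y$, and $\eps_y\le C|E|$. In the same way, we get
\begin{equation}\label{outside}
|r_y(x)-Ex|\le C|E|\big(1+|x/\ell-y|\big).
\end{equation}

\medskip
$\bullet$ We measure the elongation of the sample along lattice lines, going around the bad sites. Let $\alpha$ be one of the six vectors $e_i$, $e_i+e_j$ with $i<j$. Let $\beta$ be a vector of the canonical basis orthogonal to $\alpha$. With $H$ as in (P2), we set
$$\pi(z):=z+H(z)\beta,\qquad s(z):=r_{\pi(z)}(\ell z)\cdot\alpha .$$
The sites $\pi(z)$ and $\pi(z+\alpha)$ are good, and at distance at most $3$. For a rigid motion $r$, the function $r\cdot\alpha$ is constant along $\alpha$. Therefore \eqref{neighbours} yields
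\begin{equation}\label{increment}
|s(z+\alpha)-s(z)|\le C\big(H(z)\,\eps_{\pi(z)}+H(z+\alpha)\,\eps_{\pi(z+\alpha)}\big).
\end{equation}

Let $\Lambda:=\{-8,\dots,\lceil L/\ell\rceil+8\}^3$. It splits into lattice segments parallel to $\alpha$, and we denote by $\Lambda'$ the set of their ends. If $z\in\Lambda'$, the ball $B^7_{\pi(z)}$ does not meet $Q_L$, because $\beta$ is orthogonal to $\alpha$. So \eqref{outside} gives $|s(z)-\ell Ez\cdot\alpha|\le C|E|H(z)$. Summing \eqref{increment} along all the segments, we obtain
\begin{equation}\label{elongation}
L^3|E\alpha\cdot\alpha|\le C\sum_{z\in\Lambda}H(z)\,\eps_{\pi(z)}+C|E|\sum_{z\in\Lambda'}H(z).
\end{equation}

\medskip
$\bullet$ Let $\eps'_y$ be the part of the integral $\eps_y$ that comes from $Q_L$. The remainder $\eps_y-\eps'_y$ is at most $C|E|$, and it vanishes if $B^7_y\subset Q_L$. We introduce
$$
X_L:=\sum_{z\in\Lambda'}H(z)+\sum_{z\in\Lambda}H(z)\,\mathbf 1_{\{B^7_{\pi(z)}\not\subset Q_L\}},
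\qquad
W(y):=\sum_{h\ge1}h\,\mathbf 1_{\{H(y-h\beta)=h\}} .
$$
By (P2), $\EE X_L\le CL^2$, and all the moments of $W(y)$ are bounded uniformly in $y$. Grouping the sites $z$ according to $y=\pi(z)$, we deduce from \eqref{elongation} that
$$L^3|E\alpha\cdot\alpha|\le C\sum_yW(y)\,\eps'_y+C|E|X_L,$$
where $y$ runs over the $O(L^3)$ sites such that $B^7_y$ meets $Q_L$.

Let $I_L$ be the infimum in the theorem, and $p'=p/(p-1)$. We apply H\"older's inequality and take the infimum over $u$. This gives
$$L^3|E\alpha\cdot\alpha|\le C\Big(\sum_yW(y)^{p'}\Big)^{1/p'}I_L^{1/p}+C|E|X_L .$$
Taking expectations, and using H\"older's inequality once more, we end up with
$$|E\alpha\cdot\alpha|\le C\big(L^{-3}\,\EE I_L\big)^{1/p}+C|E|/L .$$
The six numbers $E\alpha\cdot\alpha$ determine $E$, and Theorem \ref{rigid} follows. \qed

\section{Estimates for four slip systems}\label{sec5}

In this section $\cS=\cS_4$, and bridges are $c$-bridges. We look for divergence-free fields that satisfy
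\begin{equation}\label{hex}
\pa_c(u\cdot c)=0\quad\text{in each grain.}
\end{equation}

\subsection{Local correctors}

Let $\Omega_G$ be the union of the grains that can be reached from $G$ in at most $m$ steps, each step joining two grains that touch.

\begin{proposition}\label{correctors}
There are absolute integers $m$ and $k$ such that the following holds almost surely. To each grain $G$ one can attach a constant $K_G<\infty$ and a linear map $U\mapsto v_G[U]$, from smooth divergence-free fields to Lipschitz divergence-free fields, in such a way that:
\begin{itemize}
\item[i)] this map and $K_G$ depend only on the grains of $\Omega_G$ and their rotations;
\item[ii)] $v_G[U]$ is supported in $\Omega_G$, and $\|\na v_G[U]\|_{L^\infty}\le K_G\|\na U\|_{C^k(\Omega_G)}$;
\item[iii)] $u:=U+\sum_Gv_G[U]$ satisfies \eqref{hex}.
\end{itemize}
\end{proposition}

\begin{proof}
We correct $U$ successively near the vertices and bridges, near the edges, in the grains, and at the faces. All the balls and cut-off functions below are chosen independently of $U$. They are taken so small that the work on each piece is done in a convex neighbourhood of it, contained in the grains that meet it. Recall that a divergence-free field $Z$ on a convex set containing $y$ is the curl of
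\begin{equation}\label{potential}
\int_0^1s\,Z\big(y+s(x-y)\big)\times(x-y)\,ds .
\end{equation}

\medskip
{\em Step 1.} We call {\em nodes} the vertices and the bridges. By Lemma \ref{generic}, they are disjoint compact convex sets. For each node $N$, we pick $y_N\in N$, and a cut-off function $\chi_N$ equal to $1$ near $N$. We take the supports of the $\chi_N$ pairwise disjoint. Let $\Psi_N$ be the potential \eqref{potential} of $U-U(y_N)$, centered at $y_N$. Then
$$U_1:=U-\sum_N\curl(\chi_N\Psi_N)$$
is constant near each node.

\medskip
{\em Step 2.} The nodes cut the edges into segments. Let $I=[y,y']$ be one of them. The field $U_1$ is equal to a constant $b$ near $y$, and to a constant $b'$ near $y'$. With the notation of Lemma \ref{generic} iii), we write $b'-b=\sum\beta_im_i$, and set
$$
V(x):=b+\sum_{i=1}^3\beta_i\,f\Big(\frac{\xi_i\cdot(x-y)}{\xi_i\cdot(y'-y)}\Big)\,m_i ,
$$
where $f$ is smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. We have $\xi_i\cdot m_i=0$, $\xi_i\cdot c_i=0$, and $m_i\cdot c_j=0$ for $j\ne i$. Hence $V$ is divergence-free, and $\pa_{c_j}(V\cdot c_j)=0$ for all three grains around $I$. Moreover $V=U_1$ on two small disjoint balls centered at $y$ and $y'$.

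The potential \eqref{potential} of $V-U_1$, centered at $y$, vanishes on the first ball. On the second one it is a gradient $\na\theta$, with $\theta(y')=0$. Subtracting the gradient of a cut-off of $\theta$, we obtain a potential $\Psi_I$ that vanishes near both $y$ and $y'$. Let $I'$ be a compact subsegment of the interior of $I$, such that $\Psi_I=0$ near the closure of $I\setminus I'$. Let $\chi_I$ be equal to $1$ near $I'$, with a support that avoids the nodes and the other segments. Then
$$U_2:=U_1+\sum_I\curl(\chi_I\Psi_I)$$
is still constant near the nodes, and coincides near each segment with the corresponding field $V$.

\medskip
{\em Step 3.} Fix a grain $G$ with axis $c$, and let $g:=\pa_c(U_2\cdot c)$. By the previous steps, $g$ vanishes in $G$ outside a fixed compact set, which avoids $\Sigma_G$ and the bridges of $G$. From each point of this set, one of the two half-lines directed by $\pm c$ misses $\Sigma_G$. We can therefore find finitely many functions $\chi_j$, with sum $1$ on this set, and signs $\sigma_j$, such that $\operatorname{supp}\chi_j+\R_+\sigma_jc$ misses $\Sigma_G$. The function
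$$\zeta(x):=-\sum_j\sigma_j\int_0^\infty(\chi_jg)(x-s\sigma_jc)\,ds$$
vanishes in a fixed neighbourhood of $\Sigma_G$, and $\pa_c\zeta=-g$ in $G$.

Next, a plane orthogonal to $c$ contains finitely many points of $\Sigma_G$. So from each point outside $\Sigma_G$ there is a half-line, directed by a unit vector $t\perp c$, that misses $\Sigma_G$. With a second partition of unity $(\tilde\chi_j)$, and directions $t_j$ chosen accordingly, we set
$$\Xi(x):=\sum_j\Big(\int_0^\infty(\tilde\chi_j\zeta)(x-st_j)\,ds\Big)\,c\times t_j,\qquad Z:=\curl\Xi .$$
Then $Z\cdot c=\zeta$ in $G$, so that $U_2+Z$ satisfies \eqref{hex} in $G$. Since $\Xi$ vanishes near $\Sigma_G$, so does $Z$. By Stokes' formula, $Z$ has zero flux through each face of $G$.

\medskip
{\em Step 4.} It remains to extend $Z$ continuously across the faces. Let $F$ be an open face of $G$, with unit normal $\nu$, shared with a grain $G'$ of axis $c'$. A field $\curl(\psi c)=\na\psi\times c$ is divergence-free and orthogonal to $c$. It can thus be added in $G$ without affecting \eqref{hex}, and the same goes for $\na\psi'\times c'$ in $G'$. We look for $\psi,\psi'$ such that
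\begin{equation}\label{gluing}
Z+\na\psi\times c=\na\psi'\times c'\quad\text{on }F .
\end{equation}
The normal component of this equation is
$$\dv_F\big(\psi\,c\times\nu-\psi'\,c'\times\nu\big)=-Z\cdot\nu .$$
The right-hand side has mean zero and compact support in $F$. By Bogovskii's formula \cite[Section III.3]{Galdi}, it is the divergence of a smooth tangent field with compact support in $F$. By Lemma \ref{generic} ii), $c\times\nu$ and $c'\times\nu$ form a basis of the tangent plane. This determines $\psi$ and $\psi'$ on $F$.

The tangential component of \eqref{gluing} then prescribes $\pa_\nu\psi\ \nu\times c-\pa_\nu\psi'\ \nu\times c'$. For the same reason, it determines $\pa_\nu\psi$ and $\pa_\nu\psi'$ in $C_c^\infty(F)$. We extend $\psi$ and $\psi'$ as affine functions of the normal variable, and cut them off so close to $F$ that their supports meet no other face.

Let $\tilde v_G$ be equal to $Z+\sum_F\na\psi_F\times c$ in $G$, to $\na\psi'_F\times c'$ in the neighbour across each face $F$, and to zero elsewhere. It is Lipschitz and divergence-free, and $U_2+\sum_G\tilde v_G$ satisfies \eqref{hex}.

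\medskip
Finally, we assign each correction of Steps 1 and 2 to one grain that contains the corresponding node or segment. We let $v_G[U]$ be the sum of $\tilde v_G$ and of the corrections assigned to $G$. Each step is linear, gives zero on constant fields, loses a bounded number of derivatives, and uses only the results of the previous steps in nearby grains. This gives i) and ii).
\end{proof}

\subsection{The global flow}

We now prove Theorem \ref{ductile}. We require $\delta\le1/(100m)$, and define the good sites with
$$K_z:=\sum_{G\cap B_z^2\ne\emptyset}K_G .$$
On $A_z$, the sets $\Omega_G$ for the grains in this sum are contained in $B^3_z$. So $K_z$ has the locality required in section \ref{blocks}.

\medskip
$\bullet$ We first freeze the bad regions. Let $\cC$ be a cluster of bad sites, identified with the union of the corresponding cubes, and pick $x_\cC\in\cC$. Distinct clusters are at distance at least $\ell$. Let $\chi_\cC$ be equal to $1$ near $\cC$, supported in its $\ell/3$-neighbourhood, with derivatives bounded independently of $\cC$. We set
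$$
U:=Ex-\sum_\cC U_\cC,\qquad U_\cC:=\tfrac13\curl\Big(\chi_\cC\,\big(E(x-x_\cC)\big)\times(x-x_\cC)\Big).
$$
Since $E$ is trace-free, $U$ is smooth and divergence-free, and it is equal to the constant $Ex_\cC$ near $\cC$.

Let $u:=U+\sum_Gv_G[U]$. By Proposition \ref{correctors}, $D(u)\in\cS(x)$ almost everywhere. Suppose that $v_G[U]\neq0$. By ii), $\na U$ does not vanish at some point of $\Omega_G$. This point lies in the cube of a good site $z$. By the choice of $\delta$, the grain $G$ meets $B^2_z$, so that $K_G$ is one of the terms of the sum $K_z\le K$, and $\Omega_G\subset B^3_z$.

Let $N_y$ be one plus the largest diameter of a bad cluster at distance less than $10\ell$ from $\ell y$, with $N_y=1$ if there is none. The previous remarks show that, in the cube of the site $y$,
\begin{equation}\label{majorant}
|E|+\sum_\cC|\na U_\cC|+\sum_G|\na v_G[U]|\le C|E|\,N_y^2 .
\end{equation}
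By (P1), all the moments of $N_y$ are bounded uniformly in $y$.

\medskip
$\bullet$ To meet the boundary condition in \eqref{Phi}, we keep in the formula
$$u=Ex-\sum_\cC U_\cC+\sum_Gv_G[U]$$
only those terms of the two sums that are supported in $Q_L$. Each of them is divergence-free and compactly supported. So the resulting field $u^L$ is admissible in \eqref{Phi}, and its gradient obeys the bound \eqref{majorant}. It coincides with $u$ in the cube of $y$, unless $\dist(\ell y,\pa Q_L)\le CN_y$. Summing over the sites whose cubes meet $Q_L$, we get
$$
\int_{Q_L}\Big(|D(u^L)|^p+M\dist\big(D(u^L),\cS(x)\big)^p\Big)
\le C|E|^p\sum_yN_y^{2p}\Big(1+M\,\mathbf 1_{\{\dist(\ell y,\pa Q_L)\le CN_y\}}\Big).
$$
The expectation of the right-hand side is at most $C|E|^p(L^3+ML^2)$. We divide by $L^3$ and let $L\to\infty$ with $M$ fixed. This gives $\Phi_M(E)\le C|E|^p$ with $C$ independent of $M$, and completes the proof of Theorem \ref{ductile}. \qed

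\end{document}
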